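\documentclass[onecolumn,journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{corollary}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\calQ{\mathcal{Q}}
\def\calD{\mathcal{D}}
\def\calB{\mathcal{B}}
\def\calK{\mathcal{K}}
\def\one{\mathbf{1}}
\def\eqdef{\triangleq}

\title{Ising Model on Arbitrary Graphs: Boundary Irrelevance at All Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose every spin of an Ising model is observed through a noisy channel. Yu and Polyanskiy proved that, on Galton--Watson trees, the true spins on a distant boundary then add no information about the root. We prove this for the ferromagnetic Ising model on every graph and at every temperature. Revealing all spins at distance at least $R$ changes the posterior mean by at most $4\ln\frac{4}{1-z}\cdot z^R$ in mean square, where $z$ is the Bhattacharyya coefficient of the channel. The bound does not depend on the graph or the couplings, and the rate $z$ is optimal. There is no belief propagation (BP) recursion on a general graph. In its place we prove a new correlation inequality, which bounds two-point correlations in external fields of arbitrary signs by a sum over backbones.

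We also obtain:
1) independent noise on the observed spins costs at most a universal constant factor of $\chi^2$-information, on every graph;
2) uniqueness of the non-trivial solution of the cavity equation for trees of arbitrary ferromagnetic blocks, with or without survey;
3) optimality of estimators that use only nearby observations;
4) recovery of the tail $\sigma$-field from arbitrarily noisy observations;
5) a finite Markov length at every noise level.
\end{abstract}

\section{Main result and motivation}\label{sec:intro}

We study the posterior mean of one spin of an Ising ferromagnet, given noisy observations. Let $G=(V,E)$ be a locally finite graph with couplings $J_e\in[0,\infty)$ and fields $h_u\in[0,\infty)$. If $G$ is finite, let $X\in\{\pm1\}^V$ have the law
\[
\PP[X=\sigma]\propto\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{u\in V}h_u\sigma_u\Big).
\]
If $G$ is infinite, let $X$ follow the infinite-volume limit of these laws, with either free or plus boundary conditions. We call any such $X$ a \emph{ferromagnet}. Broadcasting on trees is the free state on a tree with $h=0$.

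Each vertex $u$ emits a \emph{survey} $Y_u$. Given $X$, the surveys are independent, and $Y_u$ has law $P_u^{\pm}$ when $X_u=\pm1$. The channel $(P_u^+,P_u^-)$ may have any alphabet and need not be symmetric. Its Bhattacharyya coefficient
\[
z_u\eqdef\int\sqrt{dP_u^+\,dP_u^-}\in[0,1]
\]
equals $1$ only when the channel is \emph{trivial}, that is, when $P_u^+=P_u^-$.

Fix a root $o$. Let $\Lambda_R$ and $\partial\Lambda_R$ be the sets of vertices at distance at most $R$ and exactly $R$ from $o$. We compare an observer who sees only the nearby surveys with one who sees all surveys and all distant spins:
\[
\Delta_R\eqdef\EE\Big[\big(\EE[X_o\mid Y,X_{V\setminus\Lambda_{R-1}}]-\EE[X_o\mid Y_{\Lambda_R}]\big)^2\Big].
\]
\emph{Boundary irrelevance} is the statement that $\Delta_R\to0$. Our main result is that it always holds, at a universal rate.

\begin{thm}\label{thm:main}
Consider any ferromagnet on any graph, and let $R\ge1$. Suppose that $z_u\le\bar z_j$ for all $u\in\partial\Lambda_j$ and $0\le j\le R$, with $\bar z_R<1$. Then
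\[
\Delta_R\le 4\ln\frac{4}{1-\bar z_R}\cdot\prod_{j=0}^{R-1}\bar z_j .
\]
In particular, if $z_u\le z<1$ for all $u$, then $\Delta_R\le4\ln\frac{4}{1-z}\cdot z^R$.
\end{thm}

The theorem covers critical and low temperatures, nonamenable graphs and unbounded degrees. The rate cannot be improved. On a ray with $h=0$ and erasure surveys of erasure probability $z$, we have $\Delta_R\to z^{R+1}$ as the couplings tend to infinity.

Theorem \ref{thm:main} follows from a multiplicative inequality, which is informative even when there are no surveys. Take a finite ferromagnet with $h=0$ and a set $\Pi\subseteq V$, which we call the \emph{boundary}. Vertices outside $\Pi$ emit surveys as before. Each spin in $\Pi$ is observed through a binary symmetric channel (BSC) with crossover probability $\frac{1-\eta}{2}$. The $\chi^2$-information about the root is
\[
I(\eta)\eqdef\EE\big[\EE[X_o\mid\text{all observations}]^2\big].
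\]
Let $\zeta$ be the maximum of $z_{u_0}z_{u_1}\cdots z_{u_{k-1}}$ over self-avoiding paths $o=u_0,\dots,u_k$ whose only vertex in $\Pi$ is $u_k$. If there is no such path, set $\zeta=0$.

\begin{thm}\label{thm:noise}
For every $\eta\in(0,1]$ we have $I(\eta)\ge(\eta/2)^{2\zeta}\,I(1)$. In particular, $I(\eta)\ge\frac{\eta^2}{4}I(1)$.
\end{thm}

\subsection{Cavity equations with loops}\label{sec:cavity}

We describe a binary-input channel by its \emph{message law} $\nu$, the law of $T=\EE[\text{input}\mid\text{output}]$ under a uniform $\pm1$ input. This is a probability measure on $[-1,1]$ with mean zero. The variable $T$ is a sufficient statistic, and its law given the input $\sigma$ is $(1+\sigma t)\nu(dt)$. With $r(t)\eqdef\sqrt{1-t^2}$, the Bhattacharyya coefficient is $\int r\,d\nu$. The trivial channel is $\delta_0$, and the BSC above is $\beta_\eta\eqdef\frac12(\delta_\eta+\delta_{-\eta})$.

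A \emph{block} is a finite zero-field ferromagnet with a root and a set of other vertices called \emph{terminals}. Fix a law for a random block and a law for a random integer $d\ge0$. Let $G_0$ be the single vertex $o$, and let $\Pi_0=\{o\}$. To obtain $G_{n+1}$ from $G_n$, attach to each vertex of $\Pi_n$ an independent number $d$ of independent blocks, by their roots. The terminals of the new blocks form $\Pi_{n+1}$.

The observer knows $G_n$, sees the spins in $\Pi_0,\dots,\Pi_{n-1}$ through a survey channel $\nu_{\rm s}$, and sees the spins in $\Pi_n$ through a channel $\nu$. Let $\calQ\nu$ be the law of the posterior mean of $X_o$ when $n=1$. Blocks meet only at cut vertices, so for general $n$ this law is $\calQ^n\nu$. The \emph{cavity equation} is $\calQ\nu=\nu$.

\begin{thm}\label{thm:cavity}
Suppose that $\nu_{\rm s}\ne\delta_0$ or $\PP[d\ge2]>0$. Then $\calQ$ has a fixed point $\nu^*$ such that $\calQ^n\nu\to\nu^*$ for every $\nu\ne\delta_0$. Hence the cavity equation has at most one non-trivial solution. If $\nu^*\ne\delta_0$, the convergence is exponentially fast in the Wasserstein distance $W_2$.
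\end{thm}

When the block is a single edge, $\calQ$ is the BP operator of \cite{YP} in different coordinates. When the block is a clique, we get broadcasting on hypertrees of any uniformity with Curie--Weiss weights.

\subsection{Boundary irrelevance and previous work}

On Galton--Watson trees, irrelevance of the boundary and of noise on the boundary was conjectured in \cite{MNS,KMS,MX,ACGP} because of its consequences for the stochastic block model. Those papers proved it in parts of the parameter range. The Bhattacharyya coefficient appears in \cite{ACGP}, in a contraction estimate that holds when the signal-to-noise ratio is low or high enough. Yu and Polyanskiy \cite{YP} settled the whole range by strengthening the stringy tree lemma of \cite{EKPS}. Their result gives no rate of convergence. Janson and Mossel \cite{JM} had shown earlier that noise does not move the Ising reconstruction threshold on trees. The phenomenon is not a general feature of spin systems: it can fail for the Potts model with four or more states, already on trees \cite{GP}.

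For graphs with cycles, the results we know of restrict the geometry, the temperature or the noise. El Alaoui and Montanari \cite{EM} consider independent labels with observations on edges. They prove that posterior marginals are local on amenable graphs, on average over the root and for almost every erasure rate. Rebeschini and van Handel \cite{RvH} show that a mixing random field need not stay mixing after conditioning on observations, and that it does under monotonicity assumptions. Zhang and Gopalakrishnan prove exponential decay of conditional mutual information for general noisy Gibbs states at high temperature \cite{ZG1} or under weak noise \cite{ZG2}. For ferromagnets, Theorem \ref{thm:main} needs none of these restrictions.

\subsection{Organization of the paper}

Section \ref{sec:outline} states the two key inequalities and derives Theorems \ref{thm:main}--\ref{thm:cavity} from them. The key inequalities are proved in Section \ref{sec:details}. Section \ref{sec:imp} gives applications, and Section \ref{sec:ext} treats erasures and describes what remains open. Three elementary propositions are proved in the appendices.

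Apart from standard facts about infinite-volume limits, the only outside result we use is the FKG inequality \cite{FKG}: in a finite Ising model with nonnegative couplings and arbitrary real fields, any two spins have nonnegative covariance.

\section{Proof ideas and outline}\label{sec:outline}

The posterior is an Ising model whose fields have both signs, and we must bound the total influence of $\Pi$ on the root. The boundary can be exponentially large, so we cannot afford to bound its vertices one at a time. We instead decompose the correlation $\EE[X_of]$, for an increasing function $f$ of the observations, into nonnegative contributions of paths leaving $o$. We then show that the paths ending at $v$ pay for the influence of $v$, with a factor $1/z_u$ to spare at each vertex $u$ on the way. Since $\EE[X_of]\le\|f\|_\infty$, the size of $\Pi$ never enters.

Let $G$ be finite, and put $\theta_e=\tanh J_e$. For $F\subseteq E$ and $h\in\mathbb R^V$, write
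\[
w_F(\sigma)\eqdef\prod_{e=ux\in F}(1+\theta_e\sigma_u\sigma_x),\qquad Z_F(h)\eqdef\sum_{\sigma\in\{\pm1\}^V}w_F(\sigma)e^{h\cdot\sigma}.
\]
Our paths are the backbones of Aizenman and Fern\'andez \cite{A,AF}.

\begin{defn}[Backbone]
Fix a total order on $E$. For a walk $\omega=(u_0,e_1,u_1,\dots,e_k,u_k)$ with $u_0=o$ and $k\ge0$, set
\[
\bar\omega_0=\emptyset,\qquad\bar\omega_i=\bar\omega_{i-1}\cup\{e\ni u_{i-1}:e\le e_i\}.
\]
The walk is a \emph{backbone} if $e_i\notin\bar\omega_{i-1}$ for all $i$. We write $\bar\omega=\bar\omega_k$, $V(\omega)=\{u_0,\dots,u_k\}$ and $\theta^\omega=\prod_i\theta_{e_i}$. Let $\calB_v$ be the set of backbones that end at $v$ and do not visit $v$ earlier.
\end{defn}

For a nonnegative $2\times2$ matrix $p$ indexed by $\{\pm\}$, define
\[
A(p)\eqdef\sqrt{p_{++}p_{--}},\qquad B(p)\eqdef\sqrt{p_{+-}p_{-+}},\qquad M(p)\eqdef2\big(A(p)-B(p)\big).
\]
The following correlation inequality is the main new tool. It is proved in Section \ref{sec:pf_backbone}.

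\begin{thm}[Backbone inequality]\label{thm:backbone}
Let $\theta\in[0,1]^E$, $h\in\mathbb R^V$ and $v\in V$. Define the matrix $Z^{ov}(h)$ by
\[
Z^{ov}_{ab}(h)=\sum_{\sigma:\,\sigma_o=a,\,\sigma_v=b}w_E(\sigma)e^{h\cdot\sigma}.
\]
Then
\begin{equation}\label{eq:backbone}
M\big(Z^{ov}(h)\big)\le\sum_{\omega\in\calB_v}\theta^\omega\,Z_{E\setminus\bar\omega}\big(h\one_{V\setminus V(\omega)}\big).
\end{equation}
\end{thm}

\begin{remark}
The left side of \eqref{eq:backbone} is at least $Z_E(h)$ times the covariance of $\sigma_o$ and $\sigma_v$; see \eqref{eq:Mcov}. At $h=0$ there is equality, and we recover the usual backbone expansion of the two-point function. Two features matter for us. The fields may have any signs, and each term on the right is a single partition function with no field on the backbone.
\end{remark}

We now return to inference. Consider a finite zero-field ferromagnet, so that $\theta_e<1$ for all $e$. Let each vertex $u$, including those in $\Pi$, be observed through a channel $\nu_u$ with output $T_u$. With $Z_0=Z_E(0)$ and $\nu=\bigotimes_u\nu_u$,
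\[
\PP[X=\sigma,\ T\in dt]=Z_0^{-1}w_E(\sigma)\prod_u(1+\sigma_ut_u)\;\nu(dt).
\]
Since $w_E>0$, the posterior mean $m(t)=\EE[X_o\mid T=t]$ is defined and smooth on $[-1,1]^V$. Let
\[
(p_v)_{ab}\eqdef Z_0^{-1}\sum_{\sigma:\,\sigma_o=a,\,\sigma_v=b}w_E(\sigma)\prod_{u\ne v}(1+\sigma_ut_u)
\]
be the density of $(X_o,X_v,T_{V\setminus v})$. Throughout, \emph{increasing} means bounded, Borel and nondecreasing in each coordinate. By FKG, $m$ is increasing and $M(p_v)\ge0$.

\begin{defn}[Boundary influence]
For an increasing $f$, let $\nabla_vf\eqdef\int t_vf(t)\,\nu_v(dt_v)$. This is nonnegative because $\nu_v$ has mean zero. The \emph{influence of $\Pi$ on $f$} is
\[
\calD(f)\eqdef\sum_{v\in\Pi}\int M(p_v)\,\nabla_vf\;d\nu .
\]
\end{defn}

\begin{thm}[Influence bound]\label{thm:flow}
For all channels $(\nu_u)$ and every increasing $f$,
\[
\calD(f)\le\zeta\,\EE[X_of(T)].
\]
\end{thm}

Theorem \ref{thm:flow} is proved in Section \ref{sec:pf_flow}. We also need a simple fact about channels, proved in Appendix \ref{app:deg}.

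\begin{prop}\label{prop:deg}
A channel $\nu$ can be degraded to $\beta_\eta$ whenever $\eta\le\frac12\int t^2d\nu$. Moreover, its Bhattacharyya coefficient $z$ satisfies $\frac12\int t^2d\nu\le1-z\le\int t^2d\nu$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:noise}]
Let $\nu_v=\beta_\eta$ on $\Pi$, with $0<\eta<1$. Fix $v\in\Pi$. Conditionally on $T_{V\setminus v}$, let $a$ and $b$ be the means of $X_o$ and $X_v$, and let $c$ be their covariance. Then $|b|<1$, the output $T_v$ equals $\pm\eta$ with conditional probability $\frac{1\pm\eta b}{2}$, and
\begin{equation}\label{eq:update}
m=a+\frac{t_vc}{1+t_vb}.
\end{equation}
It follows that
\[
\EE[m^2\mid T_{V\setminus v}]=a^2+\frac{\eta^2c^2}{1-\eta^2b^2},\qquad\nabla_vm=\frac{\eta^2c}{1-\eta^2b^2}.
\]
The law of $(a,b,c)$ does not depend on the channel at $v$. Differentiating in one channel at a time gives
\begin{equation}\label{eq:deriv}
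I'(\eta)=\sum_{v\in\Pi}\EE\Big[\frac{2\eta c^2}{(1-\eta^2b^2)^2}\Big].
\end{equation}

Let $|p_v|$ be the sum of the entries of $p_v$, which is the density of $T_{V\setminus v}$. With $A=A(p_v)$ and $B=B(p_v)$, we have $c=4(A^2-B^2)/|p_v|^2$. By Cauchy--Schwarz, the product of the two column sums of $p_v$ is at least $(A+B)^2$. This says that $\sqrt{1-b^2}\ge2(A+B)/|p_v|$. Therefore
\begin{equation}\label{eq:Mcov}
M(p_v)\ge\frac{|p_v|\,c}{\sqrt{1-b^2}},
\end{equation}
and so
\[
\calD(m)\ge\sum_{v\in\Pi}\EE\Big[\frac{\eta^2c^2}{(1-\eta^2b^2)\sqrt{1-b^2}}\Big].
\]
We compare this with \eqref{eq:deriv}, using $1-\eta^2b^2\ge\sqrt{1-\eta^2}\sqrt{1-b^2}$, and obtain
\begin{equation}\label{eq:diff}
I'(\eta)\le\frac{2\,\calD(m)}{\eta\sqrt{1-\eta^2}}.
\end{equation}
Theorem \ref{thm:flow} gives $\calD(m)\le\zeta\EE[X_om]=\zeta I(\eta)$. The function $I$ is continuous on $[0,1]$, and
\begin{equation}\label{eq:integral}
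\int_\eta^1\frac{2\,ds}{s\sqrt{1-s^2}}=2\operatorname{arcosh}\frac1\eta\le2\ln\frac2\eta .
\end{equation}
Gr\"onwall's inequality now yields $I(1)\le(2/\eta)^{2\zeta}I(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the Markov property,
\[
\Delta_R=\EE\big[\EE[X_o\mid Y_{\Lambda_R},X_{\partial\Lambda_R}]^2\big]-\EE\big[\EE[X_o\mid Y_{\Lambda_R}]^2\big].
\]
This is a continuous function of the law of $X_{\Lambda_R}$, so we may assume that $G$ is finite.

Replace the fields by a ghost vertex $g$, joined to each $u$ with coupling $h_u$. This gives a zero-field ferromagnet. The event $X_g=1$ has probability $\frac12$, and conditioning on it returns the original model. We keep the balls of the original graph. Give $g$ a noiseless survey, discard the other surveys outside $\Lambda_R$, and set $\Pi=\partial\Lambda_R$.

A path from $o$ to $\Pi$ either visits $g$, where $z_g=0$, or visits every $\partial\Lambda_j$ with $j<R$. Hence $\zeta\le\prod_{j<R}\bar z_j$. By Proposition \ref{prop:deg}, the surveys on $\Pi$ can be degraded to $\beta_\eta$ with $\eta=(1-\bar z_R)/2$. Therefore
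\[
\EE\Big[\big(\EE[X_o\mid X_g,Y_{\Lambda_R},X_\Pi]-\EE[X_o\mid X_g,Y_{\Lambda_R}]\big)^2\Big]\le I(1)-I(\eta)\le1-(\eta/2)^{2\zeta}\le2\zeta\ln\frac2\eta .
\]
The left side is at least $\Delta_R/2$, which proves the theorem.
\end{proof}

\subsection{Comparison to the methods of \cite{YP} and \cite{DSS}}

The stringy tree lemma \cite{EKPS} says that independent noise on several branches is less harmful than the same noise applied once at their common parent. In \cite{YP} it is applied one generation at a time, and the work lies in making it strict. Theorem \ref{thm:flow} with $\zeta=1$ plays the role of that lemma, and the factor $\zeta$ is a quantitative form of strictness. We cannot proceed by generations, because branches are not conditionally independent when there are cycles.

The closest relative of Theorem \ref{thm:backbone} is the inequality of Ding, Song and Sun \cite{DSS}; see \cite{ABBD,Ho} for recent proofs and extensions. It bounds correlations in arbitrary fields by correlations in zero field, and these need not decay at low temperature. Our bound keeps the fields off the backbone. From \cite{DSS} we borrow the idea of an induction in which one coupling is sent to $0$ or $\infty$ while a field is retuned. We retune so that the marginal of the root is preserved, which makes the splitting exact, and we carry a separate field for each backbone.

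\subsection{Extension to broadcast without survey}

Without surveys we only have $\zeta\le1$, so Theorem \ref{thm:cavity} needs another source of contraction. It comes from vertices where two informative branches meet.

Consider a random finite zero-field model with a root and a boundary, whose realization is known to the observer. Let $\nu$ be the law of its posterior mean $m$, averaged over realizations. We say that the model \emph{has constant $\gamma$} if
\[
\EE\,\calD(\varphi\circ m)\le\gamma\int t\varphi(t)\,\nu(dt)\qquad\text{for all increasing }\varphi .
\]
The integral on the right equals $\EE[X_o\varphi(m)]$. The next two propositions are proved in Appendices \ref{app:glue} and \ref{app:branch}.

\begin{prop}[Gluing]\label{prop:glue}
Let $K$ be a finite zero-field ferromagnet with root $o$ and no observations of its own. Attach independent random models $H_1,\dots,H_k$, by their roots, at vertices $x_1,\dots,x_k$ of $K$. Unobserved roots may be attached at the same vertex. Suppose each $H_i$ has constant $\gamma$ and message law $\nu_i$.

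In $K$, let $S_i$ be conditionally independent observations of $X_{x_i}$ through $\nu_i$. Let $m_K(s)=\EE[X_o\mid S=s]$, and let $p^K_i$ be the density of $(X_o,X_{x_i},(S_j)_{j\ne i})$. Then the glued model, whose boundary is the union of the boundaries of the $H_i$, satisfies
\[
\EE\,\calD(\varphi\circ m)\le\gamma\sum_i\int M(p_i^K)\,s_i\,\varphi(m_K(s))\prod_j\nu_j(ds_j)
\]
for all increasing $\varphi$.
\end{prop}

\begin{prop}[Branching]\label{prop:branch}
Let $\nu_1,\nu_2$ be message laws on $(-1,1)$ with Bhattacharyya coefficients at most $1-\delta$. For every increasing $f$ on $(-1,1)^2$,
\[
\Big(1+\frac{\delta^2}{8}\Big)\int\big[s_1r(s_2)+s_2r(s_1)\big]f\,d\nu_1d\nu_2\le\int(s_1+s_2)f\,d\nu_1d\nu_2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:cavity}]
Build all the $G_n$ and their spins on one probability space. Let $m_n^\nu$ be the posterior mean on $G_n$ with boundary channel $\nu$, and let $I_n(\eta)=\EE[(m_n^{\beta_\eta})^2]$.

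The variable $m_n^{\beta_1}$ is the conditional mean of $X_o$ given the infinite graph, all surveys, and all spins in $\Pi_n$ and beyond. It is thus a backward martingale, and converges in $L^2$. Let $\nu^*$ be the law of the limit. The operator $\calQ$ is weakly continuous, because posterior means and densities on a fixed finite graph are continuous in $t$. Hence $\calQ\nu^*=\nu^*$.

Any $\nu\ne\delta_0$ can be degraded to some $\beta_{\eta_0}$ with $0<\eta_0<1$, and then
\begin{equation}\label{eq:W2}
W_2(\calQ^n\nu,\calQ^n\beta_1)^2\le\EE\big[(m_n^{\beta_1}-m_n^\nu)^2\big]\le I_n(1)-I_n(\eta_0).
\end{equation}
If $\nu^*=\delta_0$, then $I_n(1)\to0$ and we are done. Otherwise it suffices to show that the right side of \eqref{eq:W2} decays exponentially, since we can apply \eqref{eq:W2} to both $\nu$ and $\nu^*$. If the survey has Bhattacharyya coefficient $z<1$, then $\zeta\le z^n$ on $G_n$, and Theorem \ref{thm:noise} gives the decay.

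It remains to treat $\nu_{\rm s}=\delta_0$, with $I^*\eqdef\int t^2d\nu^*>0$ and $P\eqdef\PP[d\ge2]>0$. Use the boundary channel $\beta_\eta$ with $\eta\in[\eta_0,1)$. All message laws below are then symmetric and carried by $(-1,1)$.

\emph{Step 1: branches are uniformly informative.} Theorem \ref{thm:noise} gives $I_n(\eta)\ge\eta_0^2I^*/4$. So $\calQ^n\beta_\eta$ can be degraded to $\beta_{\eta_1}$, where $\eta_1=\eta_0^2I^*/8$. Let $\calK\nu$ be the message law of one random block whose terminals are observed through $\nu$. We have $\calK\beta_1\ne\delta_0$ since $I^*>0$, and so $\calK\beta_{\eta_1}\ne\delta_0$ by Theorem \ref{thm:noise}.

Call a random block with independent copies of $G_n$ at its terminals a \emph{branch}. Any positive number of branches joined at the root can be degraded to $\calK\beta_{\eta_1}$. By Proposition \ref{prop:deg}, their Bhattacharyya coefficient is at most $1-\delta$, where $\delta=\frac12\int t^2\,d\calK\beta_{\eta_1}>0$ does not depend on $n$ or $\eta$.

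\emph{Step 2: one generation contracts.} The model $G_0$ has constant $1$. Suppose $G_n$ has constant $\gamma$. Apply Proposition \ref{prop:glue} to a block, and bound the right side by Theorem \ref{thm:flow} with the terminals as boundary. This shows that a branch has constant $\gamma$.

Next let $K$ be a single vertex, with $x_1=x_2=o$. Then $M(p_1^K)=r(s_2)$, $M(p_2^K)=r(s_1)$ and $m_K=\frac{s_1+s_2}{1+s_1s_2}$. We join one branch to $j-1$ others and apply Propositions \ref{prop:glue} and \ref{prop:branch}. By induction on $j$, any $j\ge2$ branches joined at the root have constant $\gamma/(1+c)$, where $c=\delta^2/8$.

Fix an increasing $\varphi$, and let $L_j=\EE[X_o\varphi(m)\mid d=j]$ on $G_{n+1}$, where $d$ is the number of blocks at $o$. We claim that $L_j\ge L_1/2$ for $j\ge2$. By symmetry we may replace $\varphi$ by its odd part. If $\nu_1$ and $\nu_2$ are the laws of one branch and of the other $j-1$, then
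\[
L_j=\int(s_1+s_2)\,\varphi\Big(\frac{s_1+s_2}{1+s_1s_2}\Big)d\nu_1d\nu_2 .
\]
The integrand is nonnegative, and it is at least $s_1\varphi(s_1)$ when $s_1s_2\ge0$. For each $s_1$ this event has $\nu_2$-probability at least $\frac12$, which proves the claim.

Since $L_0=0$, the terms with $j\ge2$ make up at least a fraction $P/2$ of $\sum_j\PP[d=j]L_j$. Averaging over $d$, we find that $G_{n+1}$ has constant $\rho\gamma$, where
\[
\rho=1-\frac{cP}{2(1+c)}<1 .
\]

\emph{Step 3: integration.} Taking $\varphi(t)=t$ gives $\EE\,\calD(m)\le\rho^n$ on $G_n$, for all $\eta\in[\eta_0,1)$. We integrate \eqref{eq:diff} for each realization and take expectations. By \eqref{eq:integral}, $I_n(1)-I_n(\eta_0)\le2\rho^n\ln(2/\eta_0)$.
\end{proof}

\section{Technical details}\label{sec:details}

Both proofs use the following expansion. For $u\in V$ and $F\subseteq E$, telescoping the product over the edges at $u$ gives
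\begin{equation}\label{eq:tele}
\sigma_uw_F=\sigma_u\,w_{\{e\in F:\,e\not\ni u\}}+\sum_{e=ux\in F}\theta_e\,\sigma_x\,w_{F\setminus\{e'\ni u:\,e'\le e\}}.
\end{equation}
If $F=E\setminus\bar\omega$ for a backbone $\omega$ ending at $u$, the sum runs over the one-step extensions of $\omega$. The first term vanishes on summing over $\sigma_u$, provided that no other factor depends on $\sigma_u$.

In particular, suppose that $h$ vanishes at every vertex that can be reached from $o$ along edges with $\theta_e>0$. Iterating \eqref{eq:tele} until the walk reaches $v$ gives
\begin{equation}\label{eq:zero}
\sum_\sigma\sigma_o\sigma_vw_E(\sigma)e^{h\cdot\sigma}=\sum_{\omega\in\calB_v}\theta^\omega Z_{E\setminus\bar\omega}(h).
\end{equation}

\subsection{Proof of Theorem \ref{thm:backbone}}\label{sec:pf_backbone}

For the weight $W(\sigma)=w_E(\sigma)e^{h\cdot\sigma}$, let $Z_\pm=\sum_{\sigma_o=\pm1}W(\sigma)$. Both sums are positive, because the constant configurations have positive weight. Define
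\[
Q(\theta,h)\eqdef\sqrt{\frac{Z_-}{Z_+}}\sum_{\sigma_o=1}\sigma_vW(\sigma)-\sqrt{\frac{Z_+}{Z_-}}\sum_{\sigma_o=-1}\sigma_vW(\sigma).
\]
This expression is linear in $W$ on any family of weights with a common ratio $Z_+/Z_-$. Let $C(\theta)$ be the set of vertices joined to $o$ by edges with $\theta_e=1$, including $o$ itself. We prove a statement that is better suited to induction than Theorem \ref{thm:backbone}.

\begin{prop}\label{prop:induction}
For each $\omega\in\calB_v$, let $h^\omega\in\mathbb R^V$ be any field that agrees with $h$ outside $C(\theta)\cup V(\omega)$. Then
\[
Q(\theta,h)\le\sum_{\omega\in\calB_v}\theta^\omega Z_{E\setminus\bar\omega}(h^\omega).
\]
\end{prop}

\begin{proof}
We use induction on the number of edges with $0<\theta_e<1$. The sets $\calB_v$ and $\bar\omega$ do not depend on $\theta$. Write $C=C(\theta)$.

\emph{(a) Every edge between $C$ and $V\setminus C$ has $\theta_e=0$.} This case includes the base of the induction. If $v\notin C$, then $\sigma_v$ is independent of $\sigma_o$, so $Q=0$ and there is nothing to prove.

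If $v\in C$, then $Q=2\sqrt{Z_+Z_-}$. The spins in $C$ are all equal, so this does not depend on the fields in $C$. With $h'=h\one_{V\setminus C}$, equation \eqref{eq:zero} gives
\[
Q=\sum_\sigma\sigma_o\sigma_vw_E(\sigma)e^{h'\cdot\sigma}=\sum_{\omega\in\calB_v}\theta^\omega Z_{E\setminus\bar\omega}(h').
\]
A backbone with $\theta^\omega>0$ stays in $C$, so $h^\omega=h'$ outside $C$. The partition function $Z_{E\setminus\bar\omega}(h^\omega)$ factorizes over $C$ and $V\setminus C$. In the factor for $C$, spin-flip symmetry lets us replace the exponential by $\cosh(\sum_{u\in C}h^\omega_u\sigma_u)\ge1$. Hence $Z_{E\setminus\bar\omega}(h^\omega)\ge Z_{E\setminus\bar\omega}(h')$, as required.

\emph{(b) Splitting an edge.} Otherwise there is an edge $e=sx$ with $s\in C$, $x\notin C$ and $\tau\eqdef\theta_e\in(0,1)$. Let $J=\operatorname{artanh}\tau$. For $a\in(-J,J)$, set
\[
d_\pm=1+\tau-(1-\tau)e^{\pm2a}>0,\qquad\kappa=\tfrac12\sqrt{d_+d_-},\qquad e^{b}=\sqrt{d_+/d_-}.
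\]
Checking the four values of $(\sigma_s,\sigma_x)$ shows that
\begin{equation}\label{eq:split}
1+\tau\sigma_s\sigma_x=(1-\tau)e^{a(\sigma_s+\sigma_x)}+\kappa(1+\sigma_s\sigma_x)e^{b\sigma_s}.
\end{equation}
For $a=0$ this is the Fortuin--Kasteleyn decomposition \cite{FK}.

Let $\theta^0$ and $\theta^1$ be $\theta$ with $\theta_e$ replaced by $0$ and by $1$. Let $h^0=h+a\one_s+a\one_x$ and $h^1=h+b\one_s$. By \eqref{eq:split}, $W=(1-\tau)W^0+\kappa W^1$, where $W^i$ is the weight of $(\theta^i,h^i)$.

Under $W^1$ we have $\sigma_s=\sigma_o$. So the ratio $Z_+/Z_-$ for $W^1$ equals $d_+/d_-$ times a positive constant that does not depend on $a$. As $a$ runs through $(-J,J)$, the quotient $d_+/d_-$ takes every value in $(0,\infty)$. We choose $a$ so that $W^1$ has the same ratio as $W$. Then $W^0$ has this ratio too, and
\begin{equation}\label{eq:Qsplit}
Q(\theta,h)=(1-\tau)\,Q(\theta^0,h^0)+\kappa\,Q(\theta^1,h^1).
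\end{equation}

\emph{(c) Two bounds on $\kappa$.} Expanding $d_+d_-$ gives
\begin{equation}\label{eq:kappa}
\kappa^2=\tau^2-(1-\tau^2)\sinh^2a\le\tau^2 .
\end{equation}
Let $\ell_\pm=1-(1-\tau)e^{\pm a}$. These numbers are positive, since $(1-\tau)e^J=\sqrt{1-\tau^2}<1$. As $(1+\tau)(\cosh a+1)\ge2$, we have
\[
\ell_+\ell_-=\tau^2-2(1-\tau)(\cosh a-1)\ge\kappa^2 .
\]
Define $c$ by $e^c=\sqrt{\ell_+/\ell_-}$. Then $\kappa e^{\pm c}\le\ell_\pm$, that is,
\begin{equation}\label{eq:closed}
(1-\tau)e^{a\sigma_x}+\kappa e^{c\sigma_x}\le1\qquad\text{for }\sigma_x=\pm1 .
\end{equation}

\emph{(d) Recombining.} Both $\theta^0$ and $\theta^1$ have fewer edges with values in $(0,1)$. Also $C(\theta^0)=C$ and $C(\theta^1)\supseteq C\cup\{x\}$. We apply the induction hypothesis to the two terms of \eqref{eq:Qsplit}, with the following fields for each $\omega\in\calB_v$:
\[
\begin{array}{l|l|l}
 & \text{field for }(\theta^0,h^0) & \text{field for }(\theta^1,h^1)\\ \hline
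e\notin\bar\omega & h^\omega+a\one_s+a\one_x & h^\omega+b\one_s\\
e\text{ is a step of }\omega & h^0 & h^\omega\\
e\in\bar\omega\text{ is not a step of }\omega & h^\omega+a\one_x & h^\omega+c\one_x
\end{array}
\]
Each field for $(\theta^i,h^i)$ agrees with $h^i$ outside $C(\theta^i)\cup V(\omega)$, so these choices are allowed.

For a fixed $\omega$, add its two terms with the coefficients $1-\tau$ and $\kappa$. In the first row, the sum equals $\theta^\omega Z_{E\setminus\bar\omega}(h^\omega)$ by \eqref{eq:split}. In the other two rows, $w_{E\setminus\bar\omega}$ does not involve $\theta_e$. In the second row, the first term is zero and the second is $\frac\kappa\tau\,\theta^\omega Z_{E\setminus\bar\omega}(h^\omega)$, where $\kappa\le\tau$ by \eqref{eq:kappa}. In the third row, the sum is
\[
\theta^\omega\sum_\sigma w_{E\setminus\bar\omega}(\sigma)\,e^{h^\omega\cdot\sigma}\big[(1-\tau)e^{a\sigma_x}+\kappa e^{c\sigma_x}\big],
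\]
and \eqref{eq:closed} applies. In each case the sum is at most $\theta^\omega Z_{E\setminus\bar\omega}(h^\omega)$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:backbone}]
Every $\omega\in\calB_v$ contains $v$. So Proposition \ref{prop:induction} shows that the right side of \eqref{eq:backbone} is at least $Q(\theta,h+y\one_v)$ for every $y\in\mathbb R$. Write $Z_{ab}=Z^{ov}_{ab}(h)$, and let $A$ and $B$ refer to this matrix. We may assume $A>B$, as otherwise \eqref{eq:backbone} is trivial. From the definition of $Q$,
\[
Q(\theta,h+y\one_v)=\frac{2(A^2-B^2)}{\big(A^2+B^2+e^{2y}Z_{++}Z_{-+}+e^{-2y}Z_{+-}Z_{--}\big)^{1/2}}.
\]
The infimum of the denominator over $y$ is $A+B$. Hence the supremum of this expression is $2(A-B)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}\label{sec:pf_flow}

\begin{proof}
We let a backbone grow from $o$. When it first reaches a vertex $u$, we replace the observation at $u$ by a sample from a law $q_u$ that does not depend on the spin. Set
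\[
q_u=\begin{cases}\nu_u&\text{if }u\in\Pi\text{ or }z_u=0,\\ r\,\nu_u/z_u&\text{otherwise.}\end{cases}
\]
Then, as measures,
\begin{equation}\label{eq:q}
r\,\nu_u=z_uq_u\quad(u\notin\Pi),\qquad r\,\nu_u\le q_u\quad(u\in\Pi).
\end{equation}
For every increasing $g$ and each $\sigma=\pm1$, we have
\begin{equation}\label{eq:sandwich}
\sigma\int g(t)\big[(1+\sigma t)\nu_u(dt)-q_u(dt)\big]\ge0 .
\end{equation}
Indeed, the signed measure $\sigma[(1+\sigma t)\nu_u-q_u]$ has total mass zero. Its density with respect to $\nu_u$ is either $t$ or
\[
\sigma\sqrt{1+\sigma t}\,\big(\sqrt{1+\sigma t}-\sqrt{1-\sigma t}/z_u\big).
\]
In both cases the density is nonpositive up to some point and nonnegative after it, which gives \eqref{eq:sandwich}.

For $u\in V$, $F\subseteq E$ and $U\subseteq V$, define
\[
\Phi(u,F,U)=\sum_\sigma\sigma_uw_F(\sigma)\int f(t)\prod_{x\in U}q_x(dt_x)\prod_{x\notin U}(1+\sigma_xt_x)\nu_x(dt_x).
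\]
For a backbone $\omega$ with vertices $u_0,\dots,u_k$, let $U=\{u_0,\dots,u_{k-1}\}$, and put
\[
\Phi_\omega=\theta^\omega\,\Phi(u_k,E\setminus\bar\omega,U),\qquad\Gamma_\omega=\Phi_\omega-\theta^\omega\,\Phi(u_k,E\setminus\bar\omega,U\cup\{u_k\}).
\]
If $u_k\in U$, then $\Gamma_\omega=0$. Otherwise $\Gamma_\omega\ge0$, by \eqref{eq:sandwich} applied in the coordinate $t_{u_k}$.

In $\Phi(u_k,E\setminus\bar\omega,U\cup\{u_k\})$, the integral does not depend on $\sigma_{u_k}$. So \eqref{eq:tele} gives $\Phi_\omega=\Gamma_\omega+\sum_{\omega'}\Phi_{\omega'}$, where $\omega'$ runs over the one-step extensions of $\omega$. There are finitely many backbones, and the one of length zero has $\Phi_\omega=Z_0\EE[X_of(T)]$. Therefore
\begin{equation}\label{eq:flow}
Z_0\,\EE[X_of(T)]=\sum_\omega\Gamma_\omega\ge\sum_{v\in\Pi}\sum_{\omega\in\calB_v}\Gamma_\omega .
\end{equation}
For $v\in\Pi$ we have $\sigma_v[(1+\sigma_vt_v)\nu_v-q_v]=t_v\nu_v$. Thus, for $\omega\in\calB_v$,
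\begin{equation}\label{eq:Gamma}
\Gamma_\omega=\theta^\omega\int\nabla_vf\cdot N_\omega\prod_{x\in V(\omega)\setminus v}q_x(dt_x)\prod_{x\notin V(\omega)}\nu_x(dt_x),
\end{equation}
where
\[
N_\omega\eqdef\sum_\sigma w_{E\setminus\bar\omega}(\sigma)\prod_{x\notin V(\omega)}(1+\sigma_xt_x).
\]

Now we use the backbone inequality. For $|t|<1$ we have $1+\sigma t=r(t)e^{\sigma\operatorname{artanh}t}$. Apply Theorem \ref{thm:backbone} with $h_v=0$ and $h_x=\operatorname{artanh}t_x$ for $x\ne v$, and multiply by $\prod_{x\ne v}r(t_x)$. This gives
\[
Z_0\,M(p_v)\le\sum_{\omega\in\calB_v}\theta^\omega N_\omega\prod_{x\in V(\omega)\setminus v}r(t_x),
\]
which extends to the closed cube by continuity. Multiply by $\nabla_vf\ge0$ and integrate against $\nu$. By \eqref{eq:q} and \eqref{eq:Gamma},
\[
Z_0\int M(p_v)\,\nabla_vf\,d\nu\le\sum_{\omega\in\calB_v}\Gamma_\omega\prod_{x\in V(\omega)\setminus\Pi}z_x .
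\]
Stopping $\omega$ at its first visit to $\Pi$ and erasing loops shows that the last product is at most $\zeta$. We sum over $v\in\Pi$ and use \eqref{eq:flow} to finish the proof.
\end{proof}

\section{Implications}\label{sec:imp}

\subsection{Optimality of local estimators}

The best error probability for estimating a spin with posterior mean $m$ is $\frac12(1-\EE|m|)$. So the following is immediate from Theorem \ref{thm:main}.

\begin{corollary}
Let $z_u\le z<1$ for all $u$, and put $\epsilon_R=4\ln\frac4{1-z}\cdot z^R$. For every ferromagnet and every root, the best estimator of $X_o$ from $Y_{\Lambda_R}$ has error probability within $\frac12\sqrt{\epsilon_R}$ of the best estimator from all of $Y$. For the mean square error the gap is at most $\epsilon_R$.
\end{corollary}

The radius needed for a given accuracy thus depends only on the survey channel. Here locality refers to the data: the estimator uses the prior law of $X_{\Lambda_R}$, which may depend on the whole graph.

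\subsection{Robust reconstruction and the tail $\sigma$-field}

Theorem \ref{thm:noise} passes to the zero-field free state on any infinite graph, for finite $\Pi$ and no surveys. So the root is reconstructible from noisy observations of $\partial\Lambda_R$, as $R\to\infty$, if and only if it is reconstructible from exact ones. This extends the Ising case of \cite{JM} to all graphs. If all distant spins are observed with noise, then nothing is lost in the limit.

\begin{corollary}\label{cor:tail}
Let $X$ be a ferromagnet on an infinite connected graph, and suppose that $\sup_uz_u<1$. Then the tail $\sigma$-fields of $X$ and $Y$ coincide up to null sets. Moreover, for every function $F$ of finitely many spins,
\[
\EE[F\mid Y,X_{V\setminus\Lambda_R}]\to\EE[F\mid Y]\quad\text{in }L^1.
\]
\end{corollary}

The second statement is the conditional mixing property studied in \cite{RvH}. It holds here even when $X$ itself has a non-trivial tail.

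\begin{proof}
Let $Y'$ be the surveys outside a fixed finite set, possibly empty. Fix vertices $a_1,\dots,a_k$. Apply Theorem \ref{thm:main} with root $a_i$, with noiseless surveys at $a_1,\dots,a_{i-1}$, and with trivial surveys on the rest of the finite set. As $R\to\infty$, we get
\[
\EE[X_{a_i}\mid X_{a_1},\dots,X_{a_{i-1}},Y',X_{V\setminus\Lambda_R}]-\EE[X_{a_i}\mid X_{a_1},\dots,X_{a_{i-1}},Y']\to0\quad\text{in }L^2 .
\]
The chain rule for total variation then gives $\EE[F\mid Y',X_{V\setminus\Lambda_R}]\to\EE[F\mid Y']$ in $L^1$, for every function $F$ of $X_{a_1},\dots,X_{a_k}$. The case $Y'=Y$ is the second statement.

If $H$ is a tail event of $X$, it follows that $\EE[\one_HF]=\EE[\one_H\EE[F\mid Y']]$. By approximation this also holds for $F=\one_H$. Thus $\PP[H]=\EE[\PP[H\mid Y']^2]$, so $H$ is almost surely determined by $Y'$. The finite set was arbitrary, so $H$ agrees almost surely with a tail event of $Y$.

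Conversely, let $H$ be a tail event of $Y$. By Kolmogorov's zero--one law, $\one_H=\PP[H\mid X]$ almost surely. For every $R$, this conditional probability is a function of $X_{V\setminus\Lambda_R}$.
\end{proof}

\subsection{Markov length of the noisy Ising model}

The decay length of conditional mutual information is called the \emph{Markov length}. When it is finite, noise can be reversed by local operations, which is of interest for diffusion models \cite{HLZG,ZG2}.

\begin{corollary}
Let every spin of a ferromagnet be observed through $\beta_\eta$ with $0<\eta<1$, and let $z=\sqrt{1-\eta^2}$. Then, in nats,
\[
I\big(Y_o;Y_{V\setminus\Lambda_R}\,\big|\,Y_{\Lambda_R\setminus o}\big)\le\frac{4\eta^2}{1-\eta^2}\ln\frac4{1-z}\cdot z^{R-1}.
\]
In particular, the Markov length is at most $2/\eta^2$, on every graph and at every temperature.
\end{corollary}

\begin{proof}
Let $m=\EE[X_o\mid Y_{V\setminus o}]$ and $m'=\EE[X_o\mid Y_{\Lambda_R\setminus o}]$. The corresponding conditional means of $Y_o\in\{\pm1\}$ are $\eta m$ and $\eta m'$. Relative entropy is at most $\chi^2$-divergence, so the left side is at most $\frac{\eta^2}{1-\eta^2}\EE[(m-m')^2]$. Now apply Theorem \ref{thm:main} with a trivial survey at $o$. The last claim follows from $\ln(1/z)\ge\eta^2/2$.
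\end{proof}

\section{Further extensions}\label{sec:ext}

Theorem \ref{thm:flow} allows any channels on the boundary. For erasures it gives a sharp inequality.

\begin{thm}
In the setting of Theorem \ref{thm:noise}, reveal each spin of $\Pi$ independently with probability $\alpha\in(0,1]$, and let $I_{\rm e}(\alpha)$ be the resulting $\chi^2$-information. Then $I_{\rm e}(\alpha)\ge\alpha^\zeta I_{\rm e}(1)$.
\end{thm}

\begin{proof}
Here $\nu_v=(1-\alpha)\delta_0+\alpha\beta_1$ on $\Pi$. By \eqref{eq:update},
\[
I_{\rm e}'(\alpha)=\sum_{v\in\Pi}\EE\Big[\frac{c^2}{1-b^2}\Big],\qquad\nabla_vm=\frac{\alpha c}{1-b^2}.
\]
Then \eqref{eq:Mcov} and Theorem \ref{thm:flow} give $\alpha I_{\rm e}'(\alpha)\le\calD(m)\le\zeta I_{\rm e}(\alpha)$, and we integrate.
\end{proof}

So a random fraction $\alpha$ of any set of spins carries at least a fraction $\alpha$ of that set's information about $X_o$. Equality holds when $\Pi$ is a single vertex and there are no surveys. The differential inequality $\alpha I_{\rm e}'\le I_{\rm e}$ is an information counterpart of the bound $h\,\partial_h\langle\sigma_o\rangle\le\langle\sigma_o\rangle$, which follows from the GHS inequality \cite{GHS}.

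We leave two questions open. First, without surveys, noise on a single sphere can reduce the limiting accuracy. On a ray with $\prod_e\theta_e>0$ we have $I(\eta)=\eta^2I(1)$ at every distance. Theorem \ref{thm:cavity} excludes such a loss for branching trees of blocks, but we do not know whether it is excluded on all graphs with bounded degrees and bounded couplings. Second, our proof needs the posterior to be ferromagnetic. It does not cover $\mathbb Z_2$-synchronization on graphs with cycles, where noisy observations of $X_uX_v$ create frustration.

\appendices

\section{Proof of Proposition \ref{prop:deg}}\label{app:deg}

The second statement follows from $t^2/2\le1-r(t)\le t^2$. For the first, we may assume $\eta>0$. Let $\lambda=\eta/\int|t|\,d\nu$, so that $\lambda\le\frac12$. Given $T$, output a random sign with mean
\[
g(T)=\lambda\Big(\operatorname{sgn}T-\int\operatorname{sgn}t\,d\nu\Big)\in[-1,1].
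\]
Given the input $\sigma$, this sign has mean $\int g(t)(1+\sigma t)\,d\nu=\sigma\eta$. \hfill$\square$

\section{Proof of Proposition \ref{prop:glue}}\label{app:glue}

Let $p,p'$ be nonnegative matrices with nonnegative determinants, and write $A,B$ and $A',B'$ for their parameters. Cauchy--Schwarz gives
\[
A(pp')\ge AA'+BB',\qquad B(pp')\ge AB'+BA'.
\]
So $A+B$ is supermultiplicative, while $A^2-B^2=\det p$ is multiplicative. Hence $A-B$ is submultiplicative, that is,
\begin{equation}\label{eq:submult}
2M(pp')\le M(p)M(p').
\end{equation}

Fix the realizations of the $H_j$. Let $t^j$ denote the observations in $H_j$, let $\pi_j(t^j)$ be their density, and let $s_j$ be the posterior mean of the root of $H_j$ computed within $H_j$. Given $X_{x_j}=\sigma$, the density of $t^j$ is $\pi_j(t^j)(1+\sigma s_j)$. Therefore $m=m_K(s)$ in the glued model.

For a boundary vertex $v$ of $H_i$, conditioning on $X_{x_i}$ gives the matrix product
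\[
p_v=2\,p_i^K\,p_v^{H_i}\prod_{j\ne i}\pi_j(t^j).
\]
Both determinants are nonnegative by FKG. So \eqref{eq:submult} gives
\[
M(p_v)\le M(p_i^K)\,M(p_v^{H_i})\prod_{j\ne i}\pi_j(t^j).
\]
Multiply by $\nabla_v(\varphi\circ m)\ge0$, sum over the boundary of $H_i$, integrate, and average over the realizations. The contribution of $H_i$ to $\EE\,\calD(\varphi\circ m)$ is then at most
\[
\int M(p_i^K)\;\EE\,\calD_{H_i}(\psi\circ m_{H_i})\prod_{j\ne i}\nu_j(ds_j),
\]
where $\psi(s_i)=\varphi(m_K(s))$ with the other coordinates held fixed. The function $\psi$ is increasing, so the inner expectation is at most $\gamma\int s_i\psi(s_i)\,d\nu_i$. Summing over $i$ proves the proposition. \hfill$\square$

\section{Proof of Proposition \ref{prop:branch}}\label{app:branch}

Let $g_1(s_2)=\int s_1f\,d\nu_1$ and $g_2(s_1)=\int s_2f\,d\nu_2$. Both are nonnegative, and the right side of the proposition is
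\begin{equation}\label{eq:L}
L=\int g_1\,d\nu_2+\int g_2\,d\nu_1=\frac12\sum_{\sigma=\pm1}\sigma\int f\,(1+\sigma s_1)(1+\sigma s_2)\,d\nu_1d\nu_2 .
\end{equation}
Let $z_2$ be the Bhattacharyya coefficient of $\nu_2$, and let $q_2=r\nu_2/z_2$. By \eqref{eq:sandwich}, the functions
\[
\psi_\sigma(s_1)=\sigma\int f\,\big[(1+\sigma s_2)\,d\nu_2-dq_2\big]
\]
are nonnegative. They satisfy $\psi_++\psi_-=2g_2$. Hence
\[
L-\int g_1\,dq_2=\frac12\sum_\sigma\int(1+\sigma s_1)\psi_\sigma\,d\nu_1\ge\int(1-|s_1|)\,g_2\,d\nu_1 .
\]
Since $1/z_2\ge1+\delta$, this implies
\begin{equation}\label{eq:L2}
L\ge(1+\delta)\int r\,g_1\,d\nu_2+\int(1-|s_1|)\,g_2\,d\nu_1 .
\end{equation}
The same inequality holds with the indices exchanged. Let $\epsilon=\delta/4$. Average \eqref{eq:L}, \eqref{eq:L2} and its mirror image with weights $1-2\epsilon$, $\epsilon$ and $\epsilon$. This gives $L\ge\int kg_1\,d\nu_2+\int kg_2\,d\nu_1$, where
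\[
k(s)=1-\epsilon-\epsilon|s|+\epsilon(1+\delta)r(s).
\]
Finally, $1-r\ge s^2/2$ and $1-\epsilon-\epsilon\delta\ge\frac12$, so
\[
k-r=(1-\epsilon-\epsilon\delta)(1-r)-\epsilon|s|+\epsilon\delta\ge\frac{s^2}{4}-\epsilon|s|+\epsilon\delta\ge\epsilon\delta-\epsilon^2\ge\frac{\delta^2}{8}.
\]
As $r\le1$, we conclude that $k\ge(1+\delta^2/8)\,r$, which proves the proposition. \hfill$\square$

\end{document}
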